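\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{question}[subsection]{Question}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ap}{\mathbb{A}^p}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Lb}{\mathbf{L}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\hP}{\widehat{\Pi}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Gal}{Gal}
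\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Products of Frobenius elements]
{Independence of $\ell$ for Products of Frobenius Elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lb$ be a semisimple $E$-compatible system on a smooth variety $X$ over a finite field. Chin proved, for pure systems on curves, that the identity components of the algebraic monodromy groups of $\Lb$ are independent of $\lambda$. We show that the monodromy representations themselves come from a single representation, over a number field, of a dense subgroup of $\pi_1(X)$, and that one subgroup serves for all systems on $X$. Our main result puts Frobenius elements into such subgroups. If the monodromy groups are connected, finitely many of these subgroups together contain a Frobenius element at every closed point where Frobenius is semisimple. Apart from certain symplectic cases, one of them does so at a set of points of density one. Thus arbitrary products of suitably chosen Frobenius elements have characteristic polynomials independent of $\lambda$. Two examples show that connectedness cannot be dropped and that one subgroup need not reach all points.
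\end{abstract}

\maketitle

\section{Introduction}

Fix a smooth connected variety $X$ of positive dimension over a finite field of characteristic $p$, with fundamental group $\Pi$ and Weil group $W\subset\Pi$. Let $E$ be a number field and $\Lb$ an $E$-compatible system on $X$. This is a family of continuous representations $\rho_\lambda:\Pi\to\GL_n(E_\lambda)$, one for each finite place $\lambda\nmid p$ of $E$, such that the characteristic polynomial of each Frobenius element lies in $E[T]$ and does not depend on $\lambda$. Let $G_\lambda$ be the Zariski closure of $\rho_\lambda(\Pi)$. We start from the following theorem.

\begin{theorem}[C.~Chin]\label{thm:chin}
{\rm(See \cite[Th.~1.4]{Chin}.)} Suppose that $X$ is a curve and that $\Lb$ is semisimple and pure of integer weight. Then there are a finite extension $E'/E$, a connected split reductive $E'$-group $G_0$ and a representation $\sigma_0$ of $G_0$ which become isomorphic, over every $E'_\lambda$ with $\lambda\nmid p$, to $G_\lambda^0$ and its tautological representation.
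\end{theorem}

Earlier, Serre had treated the groups of components, and Larsen and Pink the geometric monodromy groups; see \cite{LP}. The restrictions to curves and to pure systems were removed in \cite{BGP} and \cite{DAd}. Drinfeld \cite{Dr} proved that the whole pro-semisimple completion of $\Pi$, with its Frobenius classes, is independent of $\ell$ over $\Qb$. For pure systems, Hui \cite[Th.~1.1, Cor.~1.2]{Hui} found a common form of the $G_\lambda^0$ over $E$ itself, and in the connected case assembled the $\rho_\lambda$ into an adelic representation. The geometric image is adelically open in a suitable sense, by \cite{CHT} and \cite{BGP}.

These results compare algebraic groups, and conjugacy classes of single Frobenius elements. They do not compare the traces of a product of two Frobenius elements, which depend on the representatives chosen. For a family of complex varieties much more is true, since all the $\ell$-adic monodromy representations come from one representation of a discrete group. In characteristic $p$ the model is Ihara's theory \cite{Ih}, in which closed points of a modular curve give conjugacy classes in a group of matrices over $\Z[1/p]$.

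Say that $\Lb$ is {\sl compatible on\/} a subgroup $\Delta\subset W$ if, for every $\delta\in\Delta$, the characteristic polynomial of $\rho_\lambda(\delta)$ lies in $E[T]$ and does not depend on $\lambda$. If $\Lb$ is semisimple and $\Delta$ is dense, the $\rho_\lambda$ then all extend one representation of $\Delta$ over a number field, and (\ref{thm:chin}) follows by taking Zariski closures; see (\ref{lem:formal}). The strongest form of (\ref{thm:chin}) that one might hope for is therefore a positive answer to the following.

\begin{question}\label{q}
Can one choose a Frobenius element at each closed point of $X$ so that $\Lb$ is compatible on the group which these elements generate?
\end{question}

Call a closed point {\sl semisimple\/} if its Frobenius elements are semisimple in every $\rho_\lambda$. This is expected to hold at all points. It does for the Tate modules of an abelian scheme, and under the hypotheses below it holds on a set of density one (\ref{lem:sieve}). Our main theorem concerns connected monodromy groups, the case to which (\ref{thm:chin}) reduces on a finite \'etale cover.

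\begin{theorem}\label{thm:main}
Suppose that $\Lb$ is semisimple and that the groups $G_\lambda$ are connected. There are finitely many dense subgroups $\Delta_1,\dots,\Delta_h$ of $W$ with the following properties.
\begin{itemize}
\item[(i)] The system $\Lb$ is compatible on each $\Delta_i$, and the groups $\rho_\lambda(\Delta_i)$ are finitely generated.
\item[(ii)] Every semisimple closed point has a Frobenius element in one of the $\Delta_i$.
\item[(iii)] If $G_\lambda$ has no simple factor of type $C_m$ $(m\ge1)$, the closed points which have a Frobenius element in $\Delta_1$ form a set of Dirichlet density one.
\end{itemize}
\end{theorem}

We prove (iii) under a weaker hypothesis, which excludes only certain quaternionic symplectic factors defined over $\Q$; see (\ref{thm:density}). If $E=\Q$ and $G_\ell=\operatorname{GSp}_{2m}$ for all $\ell$, one can take $h=1$; see (\ref{rem:gsp}). In general the answer to (\ref{q}) is no. The theorem fails without connectedness, and ``finitely many'' cannot be replaced by ``one''.

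\begin{theorem}\label{thm:counter}
In the following, $\Delta$ is any subgroup of $W$ which is dense in $\Pi$ and on which the system in question is compatible.
\begin{itemize}
\item[(i)] Let $p\equiv\pm2\pmod5$, and consider the first cohomology of the curves $y^5=x(x-1)(x-t)$ over $\PP^1_{\FF_p}-\{0,1,\infty\}$. There is a finite set of closed points outside which no $\Delta$ contains a Frobenius element, or even a positive power of one.
\item[(ii)] There are a curve in characteristic $7$, a $\Q(\sqrt{-3})$-compatible system on it with $G_\lambda=\GL_6$ for all $\lambda$, and two semisimple closed points, such that no $\Delta$ contains Frobenius elements at both points.
\end{itemize}
\end{theorem}

A subgroup containing Frobenius elements at all closed points is dense in $\Pi$, because a proper subgroup of a finite group misses a conjugacy class. So both examples answer (\ref{q}).

If Frobenius elements are not required, the hypothesis on components disappears, and the subgroup can be chosen before the system.

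\begin{theorem}\label{thm:universal}
There is a countable dense subgroup $\Delta\subset W$ on which every compatible system on $X$, over every number field, is compatible. Its image in each member of a semisimple system is finitely generated.
\end{theorem}

\begin{corollary}\label{cor:images}
Let $\Lb$ be semisimple. There are a reductive $E$-group $G$, a finitely generated subgroup $\Gamma\subset G(E)$ and isomorphisms $G_\lambda\cong G\otimes E_\lambda$ under which the image of $\Pi$ in $\prod_\lambda G(E_\lambda)$ is the closure of $\Gamma$. Over a finite extension of $E$, the tautological representations come from one representation of $G$.
\end{corollary}

This contains Conjecture 1.1 of \cite{Chin}. Both (\ref{thm:universal}) and (\ref{cor:images}) extend to normal $X$, since the fundamental group of a smooth dense open subset maps onto $\Pi$. The cyclotomic character shows that there is no analogue over number fields. For an obstruction to approximating $\Pi$ by a discrete group in a stronger sense, see \cite{ESS}.

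Here is the plan. In \S\ref{s:quot} we use Drinfeld's theorem to factor every system, up to twists, through semisimple groups with simply connected identity component. In \S\ref{s:forms} we give these groups $\Q$-forms, using the freedom at $p$ and at $\infty$. The use of Galois cohomology to patch local monodromy groups, and of a compact torus at the real place, is due to Hui \cite{Hui}. In \S\ref{s:indep}, strong approximation and the open image theorem of \cite{BGP} produce dense subgroups and prove (\ref{thm:universal}). In \S\ref{s:frob} we apply Kottwitz's methods \cite{Ko82,Ko86} to the conjugacy class of a Frobenius element. The obstruction to making this class rational can be moved to the real place, where it takes finitely many values; these index the $\Delta_i$. The examples are in \S\ref{s:examples}.

Two points are left open. We say nothing about closed points which are not semisimple, if there are any. We also do not know whether (\ref{thm:main})(iii) holds for the exceptional symplectic systems of (\ref{ss:exc}).

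\section{Definitions and notation}

\subsection{}
Let $\deg:\Pi\to\widehat\Z$ be the degree over $\FF_p$, and $\Pi_d$ its fibre over $d$. Thus $\Pi_0$ is the geometric fundamental group and $W=\bigcup_{d\in\Z}\Pi_d$. A subgroup is {\sl dense in $W$\/} if it meets each $\Pi_d$, $d\in\Z$, in a dense subset. The set $\Pi_\Fr$ of positive powers of geometric Frobenius elements is dense in $\Pi$.

The letter $\ell$ denotes a prime different from $p$, and $\Ap$ is the ring of finite adeles of $\Q$ away from $p$. Number fields lie in $\Qb$, and $\iota$ denotes an embedding $\Qb\to\Qb_\ell$ for some $\ell$. If $\iota$ induces the place $\lambda$ of $E$, we put $\rho_\iota=\rho_\lambda\otimes_{E_\lambda}\Qb_\ell$.

\subsection{}
Semisimple groups need not be connected. For a (pro-)semisimple group $M$ over a field $k$ of characteristic $0$, let $[M]$ be the invariant-theoretic quotient of $M$ by the conjugation action of $M^0$. A {\sl marking\/} of $M$ is a map $\Pi_\Fr\to[M](k)$, written $F\mapsto[F]$, with Zariski dense image. Isomorphisms of marked groups are required to respect the markings. A continuous homomorphism $\Pi\to M(\Q_\ell)$ with Zariski dense image defines a marking of $M$.

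\begin{lemma}\label{lem:formal}
Suppose that $\Lb$ is semisimple and is compatible on a subgroup $\Delta$ which is dense in $\Pi$. Then $E[\Delta]$ has a semisimple quotient $A$ such that, for every $\lambda$, the map $\rho_\lambda$ identifies $A\otimes_EE_\lambda$ with the linear span of $\rho_\lambda(\Pi)$. The Zariski closure $G$ of the image of $\Delta$ in $A^\times$ satisfies $G\otimes E_\lambda=G_\lambda$. Over an extension of $E$ which splits $A$, the $\rho_\lambda|_\Delta$ come from one $A$-module.
\end{lemma}

\begin{proof}
(Compare \cite[\S3]{BH}.) Let $t:E[\Delta]\to E$ be the common trace, and let $A$ be the quotient by the kernel of the form $t(ab)$. By density, $\rho_\lambda(\Delta)$ and $\rho_\lambda(\Pi)$ have the same span and the same Zariski closure. The span is a semisimple algebra, so the trace form is nondegenerate on it. Hence it is $A\otimes E_\lambda$. Zariski closure commutes with extension of scalars. Finally, once $A$ is split, the multiplicities of the simple modules in $\rho_\lambda$ are determined by $t$.
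\end{proof}

\section{Semisimple quotients of the fundamental group}\label{s:quot}

Let $\hP_\ell$ be the pro-semisimple completion of $\Pi$ over $\Q_\ell$. Its representations over $\Qb_\ell$ are the semisimple continuous representations of $\Pi$ whose irreducible constituents have determinant of finite order.

\begin{theorem}[V.~Drinfeld]\label{thm:dr}
{\rm(See \cite[\S1.4, \S\S2--3]{Dr}.)} There is a marked pro-semisimple group $\hP$ over $\Qb$ with properties {\rm(a)--(c)} below; moreover {\rm(d)} holds.
\begin{itemize}
\item[(a)] For every $\iota$, the marked groups $\hP\otimes_\iota\Qb_\ell$ and $\hP_\ell\otimes\Qb_\ell$ are isomorphic.
\item[(b)] For every $\sigma\in\Gal(\Qb/\Q)$, some $\sigma$-semilinear automorphism of $\hP$ fixes all the points $[F]$.
\item[(c)] One has $\hP/\hP^0=\Pi$, and $\hP^0$ is a product $\prod_{s\in S}H_s$ of simply connected almost simple groups.
\item[(d)] Let $M$ be a marked (pro-)semisimple group over an algebraically closed field, with $M^0$ simply connected. Every automorphism of the marked group $M$ is conjugation by an element of $M^0$.
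\end{itemize}
\end{theorem}

By (b) and (d), $\Gal(\Qb/\Q)$ acts on the normal subgroups of $\hP$, on the isomorphism classes of its representations, and on its Dynkin diagram. The last action commutes with that of $\Pi$. By (a), a representation $r$ of $\hP$ gives for each $\iota$ a semisimple representation $r_\iota$ of $\Pi$, with $\tr r_\iota(F)=\iota(\tr r([F]))$.

We need three further facts about these representations. They are pure of weight $0$ \cite[Prop.~VII.7]{Laf}. The Frobenius traces of each generate a number field \cite{De12}, so each has finitely many Galois conjugates. There are only countably many of them, by Deligne's finiteness theorem for bounded rank and ramification \cite{EK}.

\begin{lemma}\label{lem:twist}
Let $\Lb$ be semisimple. There are finitely many representations $r_j$ of $\hP$ and numbers $\alpha_j\in\Qb^\times$ such that, for every $\iota$,
$$\rho_\iota\cong\bigoplus_j r_{j,\iota}\otimes\iota(\alpha_j)^{\deg}.$$
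\end{lemma}

\begin{proof}
For one $\iota$, such a decomposition exists by \cite[1.3.4]{De80}. A power of each $\alpha_j$ is a product of Frobenius eigenvalues of $\Lb$, so $\alpha_j$ is algebraic and is a unit away from $p$. For every $\iota$, both sides are then semisimple representations of $\Pi$, and their Frobenius traces agree.
\end{proof}

\subsection{}
A quotient $\Mb$ of $\hP$ is {\sl admissible of type $S'$\/}, for a finite set $S'\subset S$, if it is of finite type, its kernel is Galois stable, and $\hP^0\to\Mb^0$ is the projection onto $\prod_{s\in S'}H_s$. It inherits a marking. A {\sl form\/} of $\Mb$ over a field $k$ of characteristic $0$ is a marked $k$-group which becomes isomorphic to $\Mb$ over $\bar k$. By (\ref{thm:dr})(b), the choice of embedding $\Qb\to\bar k$ is immaterial.

Take the sum of the Galois conjugates of a faithful representation of $\Mb$. Its $\ell$-adic realizations have traces in $\Q_\ell$ and rational Frobenius polynomials. A fixed multiple of it kills all Schur indices, and so defines a $\Q$-compatible system. We write
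$$\theta_\ell:\Pi\to M_\ell(\Q_\ell)$$
for the maps to the monodromy groups of this system. By (\ref{thm:dr})(a), $M_\ell$ is a $\Q_\ell$-form of $\Mb$.

\begin{lemma}\label{lem:blocks}
The set $S$ is countable. The orbits of $\Pi\times\Gal(\Qb/\Q)$ on $S$ are finite, and each is the type of an admissible quotient. If $\Mb_1,\dots,\Mb_n$ are admissible of disjoint types and $N\subset\Pi$ is open and normal, the image of $\hP$ in $\Pi/N\times\prod\Mb_i$ is admissible. A representation which is trivial on every $H_s$ outside these types factors through this image for small $N$.
\end{lemma}

\begin{proof}
Each $H_s$ acts nontrivially in some representation. Only finitely many factors act nontrivially in the sum of its Galois conjugates, and they form a stable set. This gives finiteness and countability. For an orbit $o$, choose a representation of $\hP/\prod_{s\notin o}H_s$ which is faithful on the identity component. The image of the sum of its conjugates is admissible of type $o$. The admissibility of the image in the product is clear. As $N$ shrinks, the kernels of the maps to these images decrease to the product of the remaining $H_s$, which gives the last assertion.
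\end{proof}

\begin{theorem}[G.~B\"ockle, W.~Gajda and S.~Petersen]\label{thm:bgp}
Let $\Mb$ be admissible. For almost all $\ell$, the group $M_\ell^0$ has a semisimple $\Z_\ell$-model $\cH_\ell$ normalized by $\theta_\ell(\Pi)$. The image of $\Pi_0$ in $\prod_\ell M_\ell(\Q_\ell)$ contains a product $\prod U_\ell$ of open subgroups $U_\ell\subset M_\ell^0(\Q_\ell)$, with $U_\ell=\cH_\ell(\Z_\ell)$ for almost all $\ell$.
\end{theorem}

This is \cite[Th.~1.1(c) and Cor.~1.4(i)]{BGP}, applied to the above $\Q$-compatible system on the finite cover of $X$ which kills the group of components. On that cover the geometric monodromy group is the simply connected group $M_\ell^0$. The model $\cH_\ell$ is its closure in the automorphism group of a $\Pi$-stable lattice.

\section{Rational forms}\label{s:forms}

\subsection{}\label{ss:tools}
We recall the results on algebraic groups that we use.
\begin{itemize}
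\item[(a)] Let $H$ be simply connected and semisimple over $\Q$. Then $H^1(\Q_v,H)=1$ for finite $v$, and $H^1(\Q,H)\to H^1(\R,H)$ is a bijection of finite sets. If each $\Q$-simple factor is noncompact at $p$ or at $\infty$, then $H(\Q)$ is dense in $H(\Ap)$. The intersection of $H(\Q)$ with a compact open subgroup of $H(\Ap)$ is finitely generated. See \cite[Ch.~5--7]{PR}.
\item[(b)] Let $I$ be connected reductive over $\Q$, and let $B(I)$ be the torsion subgroup of the Galois coinvariants of its algebraic fundamental group $\pi_1(I)$. There are functorial maps $H^1(\Q_v,I)\to B(I)$. A family of local classes, almost all trivial, comes from a global class if and only if the sum of its images is zero. For finite $v$, the set $H^1(\Q_v,I)$ is the torsion subgroup of the coinvariants of $\pi_1(I)$ under the decomposition group. See \cite[Th.~1.2, Prop.~2.6]{Ko86}.
\item[(c)] A gerbe over $\Q$ with connected reductive band has an object over $\Q$ if it has one over $\R$ and its class vanishes in $H^2(\Q,I^{\rm tor})$. Here $I^{\rm tor}$ is the largest torus quotient of the band. See \cite[\S6]{Bo}.
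\end{itemize}

\begin{lemma}\label{lem:coh}
Let $I$ be connected reductive over $\Q$.
\begin{itemize}
\item[(i)] If $I$ is semisimple, any family of local classes at the places other than $p$, almost all trivial, comes from $H^1(\Q,I)$.
\item[(ii)] If $I_\R$ has a compact maximal torus, the same holds for any such family at the finite places.
\item[(iii)] A gerbe with connected reductive band has an object over $\Q$ if it has objects over all completions and the automorphism group of a real object has a compact maximal torus.
\end{itemize}
\end{lemma}

\begin{proof}
In (i), $\pi_1(I)$ is finite, so $H^1(\Q_p,I)$ maps onto $B(I)$. In (ii), let $T$ be the compact torus. Then $H^1(\R,T)=X_*(T)/2X_*(T)$ maps onto the Galois coinvariants of $\pi_1(I)$, so $H^1(\R,I)$ maps onto $B(I)$. In both cases (\ref{ss:tools})(b) applies.

In (iii), complex conjugation acts by $-1$ on the character group $X^*$ of $I^{\rm tor}$. Hence $H^1(\Q,X^*)$ and $H^1(\R,X^*)$ are the global and the real invariants in $X^*\otimes\Q/\Z$, and the first injects into the second. By Tate--Nakayama duality, a locally trivial class in $H^2(\Q,I^{\rm tor})$ is trivial. Now use (\ref{ss:tools})(c).
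\end{proof}

\subsection{}\label{ss:gerbe}
Fix an admissible quotient $\Mb$. For a form $M$, let $H=M^0$, let $Z$ be the centre of $H$, and let $C\subset Z$ be the subgroup centralized by $M$. By (\ref{thm:dr})(d), the automorphism group of the form $M$ is the connected semisimple group $J=H/C$. Each component of $M$ is geometrically connected, since its image in $[M]$ contains a point $[F]$.

There is a form over a number field. Indeed, take a model of the group $\Mb$ over a number field. By (\ref{thm:dr})(b), each element of the Galois group of this field moves the points $[F]$ as some automorphism of $\Mb$ does. Automorphisms act on $[\Mb]$ through a finite group. So a Galois element fixing a suitable finite set of points $[F]$ fixes them all. It follows that the forms of $\Mb$ make up a gerbe over $\Q$ with connected semisimple band.

There is also a {\sl compact form\/} $M_c$ over $\R$, defined by a maximal compact subgroup of $\Mb(\C)$. Indeed, by purity each $[F]$ is the class of a semisimple element with eigenvalues of absolute value $1$. Such an element is $\Mb^0(\C)$-conjugate into $M_c(\R)$, so $[F]$ is a real point. By (\ref{ss:tools})(c), $\Mb$ has a $\Q$-form.

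\begin{lemma}\label{lem:integral}
Let $M$ be a $\Q$-form of $\Mb$, spread out to a group scheme $\cM$ over some $\Z[1/m]$. For almost all $\ell$ there is an isomorphism of forms $M_\ell\to M\otimes\Q_\ell$ carrying $\theta_\ell(\Pi)$ into $\cM(\Z_\ell)$.
\end{lemma}

\begin{proof}
Take $\ell\nmid\#Z$ so large that $\cH_\ell$ exists and that $\cM$ is, over $\Z_\ell$, an extension of a constant group by a semisimple group scheme $\cH$. Let $L$ be the maximal unramified extension of $\Q_\ell$ and $\cO$ its ring of integers. By Steinberg's theorem $H^1(L,J)=1$, so there is an isomorphism of forms $f:M_\ell\otimes L\to M\otimes L$.

The $\cO$-models $f(\cH_\ell)$ and $\cH$ are split, hence isomorphic. Since diagram automorphisms preserve $\cH$, we have $f(\cH_\ell)=a(\cH)$ for some $a\in H^\ad(L)$. We claim that $a$ lifts to $J(L)$. The boundary homomorphism
$$\partial:H^\ad(L)\to H^1(L,Z)=\Hom(\Gal(\bar L/L),Z)$$
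kills the image of $H(L)$. It also kills $\cH^\ad(\cO)$, which is the stabilizer of $\cH$. In any component of $M$, choose $g_0\in\cM(\cO)$ and $g_1\in f\theta_\ell(\Pi)$, and write $g_1=hg_0$ with $h\in H(L)$. The automorphism
$$a^{-1}\circ\Int(h)\circ\bigl(\Int(g_0)\circ a\circ\Int(g_0)^{-1}\bigr)$$
is inner and preserves $\cH$. Applying $\partial$ gives $g_0\cdot\partial a=\partial a$. As this holds for every component, $\partial a$ takes values in $C$, which proves the claim.

We may thus assume that $f(\cH_\ell)=\cH$. The cocycle of $\Gal(L/\Q_\ell)$ attached to $f$ then preserves $\cH$. So it takes values in the $\cO$-points of $\cH/C$, this group being finite over $\cH^\ad$. By Lang's theorem and Hensel's lemma it is a coboundary there. Hence we may also assume that $f$ is defined over $\Q_\ell$. Now for any $g_1=hg_0$ as above, $h$ normalizes $\cH$. Therefore $h\in\cH(\cO)$, and $g_1\in\cM(\Z_\ell)$.
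\end{proof}

Call a $\Q$-form $M$ {\sl good\/} if $M\otimes\Q_\ell\cong M_\ell$ for every $\ell$, every component of $M$ has a rational point, and $H(\Q)$ is dense in $H(\Ap)$.

\begin{proposition}\label{prop:good}
\begin{itemize}
\item[(i)] Every admissible quotient has a good form.
\item[(ii)] Suppose that $\Pi$ acts trivially on the Dynkin diagram of $\Mb$. There is a $\Q$-form $M$ with $M\otimes\Q_\ell\cong M_\ell$ for all $\ell$ and with $H$ quasi-split over $\Q_p$. Every such form is good.
\end{itemize}
\end{proposition}

\begin{proof}
Start with any $\Q$-form. The $M_\ell$ define classes in $H^1(\Q_\ell,J)$, almost all trivial by (\ref{lem:integral}). By (\ref{ss:tools})(a), a component of a $\Q$-form has a rational point as soon as it has a real point.

(i) By (\ref{lem:coh})(i) we can twist so as to obtain all the $M_\ell$ and any prescribed real form. It suffices to find a real form with a real point in every component and no compact simple factor. Fix a maximal torus of $M_c^0$ and a Weyl chamber. Let $\beta_s$ be the highest root of the factor $H_s$, and put
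$$c=\prod_s\beta_s^\vee(\zeta_s),\qquad \zeta_s=\sqrt{-1}\ \text{ in type $A_1$},\quad \zeta_s=-1\ \text{ otherwise}.$$
Each factor of $c$ is noncentral, because outside type $A_1$ some root pairs to $1$ with $\beta_s^\vee$. The stabilizer in $M_c(\R)$ of the torus and the chamber meets every component and commutes with $c$. Hence the central element $c^2$ lies in $C$, and $c$ defines a cocycle with values in $J$. The twist of $M_c$ by it has a real point in every component. Its Cartan involution $\Int(c)$ is nontrivial on every simple factor.

(ii) Here $J=H^\ad$, so some class in $H^1(\Q_p,J)$ makes $H$ quasi-split at $p$. The group $J_\R$ is an inner form of a compact group, so it has a compact maximal torus. Thus (\ref{lem:coh})(ii) gives the required form. Strong approximation holds because every factor is isotropic at $p$. The centralizer of $H$ in $M$ is a finite normal subgroup meeting every component. All its points are real in the compact form, and twisting by $H^\ad$ does not change it. So every component has a real point.
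\end{proof}

\section{Independence of $\ell$}\label{s:indep}

\subsection{}\label{ss:model}
Let $M$ be a good form. Choose isomorphisms $M_\ell\cong M\otimes\Q_\ell$, as in (\ref{lem:integral}) for almost all $\ell$. We obtain a continuous homomorphism
$$\theta:\Pi\to M(\Ap),$$
and call $(M,\theta)$ a {\sl model\/} of $\Mb$. For $F\in\Pi_\Fr$, each $\theta_\ell(F)$ has the class $[F]\in[M](\Q)$. By continuity, all the $\theta_\ell(w)$ lie in one component of $M$, for any $w\in\Pi$. Hyperspecial subgroups are maximal compact, so (\ref{thm:bgp}) shows that $\theta(\Pi_0)$ contains an open subgroup of $H(\Ap)$. Put
$$\Delta(M,\theta)=\{w\in W:\theta(w)\in M(\Q)\}.$$

\begin{proposition}\label{prop:delta}
The group $\Delta(M,\theta)$ is dense in $W$, and its image under $(\theta,\deg)$ is finitely generated. Let $\Lb$ be semisimple, and suppose that the $r_j$ of (\ref{lem:twist}) factor through $\Mb$. Then $\Lb$ is compatible on $\Delta(M,\theta)$, and each $\rho_\lambda$ factors on this group through $(\theta,\deg)$.
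\end{proposition}

\begin{proof}
Let $w\in W$ and let $N\subset\Pi_0$ be an open subgroup. Then $\theta(N)$ contains an open subgroup $U$ of $H(\Ap)$. The rational points of any component of $M$ are dense in its $\Ap$-points. So $\theta(w)U$ contains a rational point, and $wN$ meets $\Delta(M,\theta)$. The image under $(\theta,\deg)$ is an extension of a subgroup of $\Z$ by $M(\Q)\cap\theta(\Pi_0)$, which is finitely generated by (\ref{ss:tools})(a).

View the $r_j$ as representations of $M\otimes\Qb$. Comparing Frobenius traces gives $r_{j,\iota}\cong(r_j\otimes_\iota\Qb_\ell)\circ\theta_\ell$. For $\delta\in\Delta(M,\theta)$ we therefore have $\tr\rho_\iota(\delta)=\iota(t(\delta))$ for all $\iota$, where
$$t(\delta)=\sum_j\alpha_j^{\deg\delta}\,\tr r_j(\theta(\delta))\in\Qb.$$
The trace $\tr\rho_\iota(\delta)$ depends only on $\iota|_E$, so $t(\delta)\in E$. Applying this to the powers of $\delta$ gives the assertion on characteristic polynomials. The last assertion follows from (\ref{lem:twist}).
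\end{proof}

\begin{proof}[Proof of (\ref{thm:universal}) and (\ref{cor:images})]
Enumerate the orbits in $S$. For the $i$-th orbit choose an admissible quotient $\Mb_i$ of that type and a model $(M_i,\theta_i)$, with $H_i=M_i^0$. If there are only finitely many orbits, complete the sequence with trivial groups. The group $\Pi$ has countably many open subgroups. Choose a decreasing sequence $N_n$ of open normal subgroups, with trivial intersection, such that $N_n$ maps trivially to $M_i/H_i$ for $i\le n$.

Let $M^{(n)}\subset\Pi/N_n\times\prod_{i\le n}M_i$ consist of the tuples $(\gamma,g_1,\dots,g_n)$ with each $g_i$ in the component determined by $\gamma$. With the evident map $\theta^{(n)}$, this is a model of the admissible quotient in (\ref{lem:blocks}). The groups $\Delta^{(n)}=\Delta(M^{(n)},\theta^{(n)})$ decrease. Let $D_n$ be the image of $\Delta^{(n)}$ in $M^{(n)}(\Q)\times\Z$.

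We claim that $D_{n+1}\to D_n$ is onto. Let $w\in\Delta^{(n)}$. The group $\theta^{(n+1)}(\Pi_0)$ contains an open subgroup of $\prod_{i\le n+1}H_i(\Ap)$, hence an open subgroup $U$ of the last factor. The coset $\theta_{n+1}(w)U$ contains a rational point. Multiplying $w$ by a suitable element of $\Pi_0$ therefore makes the last coordinate rational without changing the others. This proves the claim.

So any element of $D_n$ extends to a compatible sequence in the $D_m$, $m\ge n$. Since each $\Pi_d$ is compact, this sequence comes from an element of $\bigcap_m\Delta^{(m)}$. The intersection thus maps onto every $D_n$, and so does some countable subgroup $\Delta$ of it. By (\ref{prop:delta}), $D_n$ maps onto the image of $W$ in $\Pi/N_n\times\Z$. Hence $\Delta$ is dense in $W$.

Compatibility on $\Delta$ depends only on the semisimplification of a system. For a semisimple system, the $r_j$ factor through some $M^{(n)}$ by (\ref{lem:blocks}). Now (\ref{thm:universal}) follows from (\ref{prop:delta}). For (\ref{cor:images}), apply (\ref{lem:formal}) and let $\Gamma$ be the image of $\Delta$.
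\end{proof}

\section{Frobenius elements}\label{s:frob}

\subsection{Constructions}\label{ss:constr}
Let $\Lb$ be as in (\ref{thm:main}), and let $r=\bigoplus r_j$ be given by (\ref{lem:twist}). For $w\in W$, the elements $\rho_\iota(w)$ and $r_\iota(w)$ differ by an element commuting with the image of $\hP$. So the connected group $G_\lambda$ normalizes the image of $\hP^0$, and must act on it by inner automorphisms. Hence $\Pi$ acts trivially on the Dynkin diagram of every $H_s$ which $r$ does not kill.

Let $S'$ be the union of the Galois orbits of these $s$. The group $\Pi$ acts trivially on the diagram of $S'$ as well. By (\ref{lem:blocks}), $r$ factors through an admissible quotient $\Mb$ of type $S'$. Fix a model $(M,\theta)$ as in (\ref{prop:good})(ii), and let $M'$ be the centralizer of $H$ in $M$. Thus $M'$ is finite and $M=HM'$.

Let $P$ be an $H$-torsor over $\Q$, and let $M^P$ be the twist of $M$ by $P$ under conjugation. By (\ref{ss:tools})(a) and Lang's theorem, $P$ has points over $\Q_p$ and over $\Ap$. Fix a point over $\Ap$, and use it to identify $M^P(\Ap)$ with $M(\Ap)$. By (\ref{prop:good})(ii), $(M^P,\theta)$ is again a model. We define
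$$\Delta_P=\Delta(M^P,\theta),\qquad P\in H^1(\Q,H)=H^1(\R,H).$$
These are the groups of (\ref{thm:main}), with $\Delta_1$ attached to the trivial torsor. They satisfy (\ref{thm:main})(i) by (\ref{prop:delta}).

\subsection{}
Fix a Frobenius element $F$ at a semisimple closed point. Then every $\theta_\ell(F)$ is semisimple. Indeed, its unipotent part lies in $H$ and is killed by all Galois conjugates of $r$, whose common kernel in $H$ is finite.

Over $\Qb$, translation by an element of $M'$ identifies each component of $M$ with $H$, compatibly with conjugation. So the semisimple elements of $M$ above $[F]$ form one closed $H$-orbit $Y$, defined over $\Q$. Its stabilizers are connected and reductive, by Steinberg's theorem for simply connected groups.

\begin{lemma}\label{lem:local}
The variety $Y$ has points over all completions of $\Q$. The stabilizer of some real point has a compact maximal torus. For almost all $\ell$, the group $\cH(\Z_\ell)$ is transitive on $Y(\Q_\ell)\cap\cM(\Z_\ell)$.
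\end{lemma}

\begin{proof}
Over $\Q_\ell$ we have the point $\theta_\ell(F)$.

Over $\Q_p$, the component containing $Y$ is $H\times^ZQ$, where the $Z$-torsor $Q$ is a part of $M'$. Embed $Z$ in a quasi-trivial torus $R$. Since $H^1(\Q_p,R)=1$, there is a $Z$-equivariant map $Q\to R$. It identifies $Y$ with a semisimple conjugacy class, defined over $\Q_p$, in the connected group $H\times^ZR$. This group is quasi-split with simply connected derived group. Such a class has a rational point, by Kottwitz's theorem \cite[\S4]{Ko82}.

Over $\R$, represent $[F]$ by $hz\in M_c(\R)$, with $h$ in the identity component and $z$ centralizing it. Let $T$ be a maximal torus of $M_c^0$ containing $h$. The form $M_\R$ is the twist of $M_c$ by a class in the cohomology of the compact adjoint group. Any such class is represented by an element of order at most $2$ in the image of $T$ \cite[III, \S4.5]{Se}. This twist changes neither $T$ nor the real point $hz$.

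For almost all $\ell$, the variety $Y$ spreads out to a closed subscheme $\mathcal Y\subset\cM$ over $\Z_\ell$ such that $\cH\times\mathcal Y\to\mathcal Y\times\mathcal Y$ is smooth and surjective with geometrically connected fibres. The last assertion follows from Lang's theorem and Hensel's lemma.
\end{proof}

\begin{proof}[Proof of (\ref{thm:main})(ii)]
Consider the gerbe $[Y/H]$. An object is an $H$-torsor $P$ with a rational point $g$ of the twist $Y^P\subset M^P$, and its automorphism group is the stabilizer $I$ of $g$. A point of $Y$ gives an object with trivial torsor. By (\ref{lem:local}) and (\ref{lem:coh})(iii), there is an object over $\Q$. Its group $I$ has a compact maximal torus over $\R$, since this property is invariant under inner twisting.

Relative to this object, the local objects $\theta_\ell(F)$ define classes in $H^1(\Q_\ell,I)$. Almost all are trivial, by the last part of (\ref{lem:local}). By (\ref{lem:coh})(ii) we can twist the global object so that it becomes isomorphic to $\theta_\ell(F)$ for every $\ell$. Let $(P,g)$ be the result.

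In $M^P(\Ap)=M(\Ap)$, the elements $g$ and $\theta(F)$ are now conjugate under $H(\Q_\ell)$ at every $\ell$, and under $\cH(\Z_\ell)$ at almost every $\ell$. So $g=a\,\theta(F)\,a^{-1}$ with $a\in H(\Ap)$. By strong approximation and (\ref{ss:model}), we can write $a=b\,\theta(w)$ with $b\in H^P(\Q)$ and $w\in\Pi_0$. Then
$$\theta(wFw^{-1})=b^{-1}gb\in M^P(\Q),$$
so the Frobenius element $wFw^{-1}$ lies in $\Delta_P$.
\end{proof}

\begin{remark}\label{rem:gsp}
The proof gives $h=\#H^1(\R,H)$. Suppose that $E=\Q$ and that $G_\ell=\operatorname{GSp}_{2m}$ for all $\ell$. Then $H^\ad\otimes\Q_\ell$ is the monodromy group of the adjoint representation, so $H$ is a form of $\Sp_{2m}$ which is split at all finite places. It is therefore split, and $h=1$.
\end{remark}

We turn to (\ref{thm:main})(iii). The next lemma is a standard sieve; compare \cite{JKZ}.

\begin{lemma}\label{lem:sieve}
For all closed points in a set of Dirichlet density one, $[F]$ is a regular semisimple class, the point is semisimple, and the image of $\Gal(\Qb/\Q)$ acting on the cocharacters of the stabilizer torus $T$ contains the Weyl group of $H$.
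\end{lemma}

\begin{proof}
Let $E_1$ be a Galois number field which splits $H$ and over which all points of $M'$ are rational. Consider large primes $\ell$ which split completely in $E_1$, and fix an embedding $E_1\to\Q_\ell$ for each. Every coset of $\cH(\FF_\ell)$ in $\cM(\FF_\ell)$ contains an element centralizing $\cH$. So for each conjugacy class $c$ of the Weyl group, a proportion at least $\epsilon>0$ of the coset is regular semisimple with stabilizer a torus of type $c$. Here $\epsilon$ does not depend on $\ell$.

For $m$ such primes, the image of $\Pi$ in $\prod\cM(\FF_\ell)$ is a union of cosets of $\prod\cH(\FF_\ell)$, by (\ref{ss:model}). By \v{C}ebotarev's theorem, the closed points for which type $c$ occurs at none of these primes have density at most $(1-\epsilon)^m$. Hence, on a set of density one, every type occurs at some prime.

For such a point the class $[F]$ is regular semisimple, so all elements above it are semisimple. The image of $\Gal(\Qb/E_1)$ in the Weyl group meets every conjugacy class, and is therefore the whole group.
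\end{proof}

\subsection{}\label{ss:exc}
Write $H=\prod_i\Res_{K_i/\Q}H_i'$ with each $H_i'$ absolutely almost simple. The $K_i$ are totally real, because $H_\R$ has a compact inner form. Call $\Lb$ {\sl exceptional\/} if, for some $i$, one has $K_i=\Q$, the group $H_i'$ is of type $C_m$ with $m\ge1$, and the number of primes $\ell$ at which $H_i'$ is not split is odd. This depends only on $\Lb$.

\begin{theorem}\label{thm:density}
If $\Lb$ is not exceptional, the model in (\ref{ss:constr}) can be chosen so that $\Delta_1$ contains a Frobenius element at each point of a set of Dirichlet density one. In particular (\ref{thm:main})(iii) holds.
\end{theorem}

\begin{proof}
We first arrange that each $H_i'$ of type $C$ is split at some real place $v_i$ of $K_i$. Such a group has an associated quaternion algebra. This algebra determines the group at the finite places, and it is split at a real place exactly when the group is. Every quaternion algebra occurs for some inner twist.

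If $K_i=\Q$, the algebra is split at $p$ and ramified at an even number of primes $\ell$, so it is split over $\R$. If $K_i\ne\Q$, there is a quaternion algebra with the same finite invariants which is split at a given real place, since another real place can correct the parity. Twist $M$ accordingly by $J=H^\ad$. This changes nothing at the finite places.

Let $F$ be as in (\ref{lem:sieve}), and write $T=\prod\Res_{K_i/\Q}T_i$. Then $B(T)$ is the sum of the groups $B_i$ of Galois coinvariants of the coroot lattices $X_*(T_i)$. If $H_i'$ is not of type $C$, every root $\alpha$ pairs to $1$ with some coroot $\beta^\vee$. Then $\alpha^\vee=\beta^\vee-s_\alpha\beta^\vee$, so $B_i=0$. If $H_i'$ is of type $C$, then $H^1(K_{i,v_i},T_i)=X_*(T_i)/2X_*(T_i)$ maps onto $B_i$, since $T_i$ is compact at $v_i$.

Prescribe local objects of $[Y/H]$ by taking $\theta_\ell(F)$ at each $\ell$, and any points of $Y$ at $p$ and $\infty$. Relative to a global object, their invariants have a sum in $B(T)$. We can make this sum zero by twisting the real object by classes in the groups $H^1(K_{i,v_i},T_i)$. The real $H$-torsor stays trivial, because $H^1(\R,\Sp_{2m})=1$. By (\ref{ss:tools})(b) there is a global object $(P,g)$ with these localizations. The torsor $P$ is trivial over $\R$, hence trivial. The last paragraph of the proof of (\ref{thm:main})(ii) now puts a conjugate of $F$ in $\Delta_1$.
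\end{proof}

\section{Two counterexamples}\label{s:examples}

\subsection{Proof of (\ref{thm:counter})(i)}
Let $L=\Q(\zeta_5)$ and $K=\Q(\sqrt5)$. The prime $p$ is inert in $L$; let $v$ be the place of $K$ above it. Let $C_t$ be the smooth projective model of $y^5=x(x-1)(x-t)$.

\subsubsection{}
For a complex fibre, $V=H^1(C_t(\C),\Q)$ is a plane over $L$, and the cup product gives a Hermitian form on it. Let $B\subset\End_L(V)$ be the quaternion algebra over $K$ whose group of elements of norm one is $\operatorname{SU}(V)$. It ramifies exactly where $V$ is anisotropic.

The holomorphic differentials are spanned by $dx/y^2$, $dx/y^3$, $dx/y^4$ and $x\,dx/y^4$. So $V$ is definite at one real place of $K$ and indefinite at the other. At $v$ it contains a unimodular lattice and $L/K$ is unramified, so it is isotropic. Hence $B$ ramifies at an odd number of finite places, none of them above $p$.

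The topological monodromy group $\Gamma$ acts on each of the four eigenspaces of $\zeta_5$ as an irreducible Gauss hypergeometric group. It is generated by two complex reflections of order $5$; see \cite{DM}. Its commutator subgroup $\Gamma'$ has index dividing $25$, so it is still irreducible on each eigenspace. The $\Q$-span of $\Gamma'$ is therefore a quaternion algebra over a subfield of $K$, from which $B$ is obtained by extension of scalars. The subfield is not $\Q$, because $B$ has different invariants at the two real places. Thus $\Gamma'$ spans $B$ over $\Q$.

\subsubsection{}
The family is smooth and proper over $\PP^1_{\Z[1/5]}-\{0,1,\infty\}$. By tame specialization \cite[Exp.~XIII]{SGA1}, we may identify the $\ell$-adic stalk in characteristic $p$ with $V\otimes\Q_\ell$, so that $\rho_\ell(\Pi_0)$ is the closure of $\Gamma$. The subgroup $\Pi'$ of elements of degree divisible by $4$ acts by $L$-linear similitudes. In particular the system is semisimple. An element of odd degree normalizes $K$ and acts nontrivially on it.

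Let $\Delta$ be as in the theorem, and let $A$ be the $\Q$-algebra of (\ref{lem:formal}). Let $D\subset A$ be the span of the commutator subgroup of $\Delta\cap\Pi'$. This subgroup acts through $\operatorname{SU}(V\otimes\Q_\ell)$, and the closure of its image contains $\Gamma'$. Hence $D\otimes\Q_\ell=B\otimes\Q_\ell$ for all $\ell$. So $D$ is a quaternion algebra over $K$, ramified at an odd number of finite places prime to $p$.

By density, $\Delta$ contains an element of odd degree. It gives an automorphism of $D$ which is nontrivial on $K$. So $D$ has the same invariant at both real places. By Hilbert reciprocity, {\sl $D$ ramifies at $v$}.

\subsubsection{}
Suppose that $\Delta$ contains a positive power $F$ of a Frobenius element at $t$. We may assume that $F\in\Pi'$. Conjugation by $F$ is then an inner automorphism of $D$. Its eigenvalues are $1$ and the ratios of the two eigenvalues of $F$ on each eigenspace of $\zeta_5$.

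These ratios are units away from $p$, and all their complex absolute values are $1$. They are also units at $p$, because $D_v^\times/K_v^\times$ is compact. So they are roots of unity. A power of the Frobenius endomorphism of the Jacobian of $C_t$ therefore lies in $L$. Since $L$ has only one place above $p$, the curve $C_t$ is supersingular.

Not all fibres are supersingular. Otherwise the Frobenius elements in $\Pi'$ would act on $B\otimes\Q_\ell$ with bounded finite order, and then so would all elements of $\Gamma$. By Burnside's theorem $\Gamma$ would be finite modulo scalars. This is impossible for an irreducible group preserving an indefinite Hermitian form. The supersingular locus is closed, so it is finite. \qed

\subsection{Proof of (\ref{thm:counter})(ii)}
Let $k=\FF_{7^4}$ and $E=\Q(\omega)$, where $\omega=e^{2\pi i/3}$. The prime $7$ splits in $E$. Let $\chi$ be a character of $k^\times$ of order $30$. Consider the Kloosterman sheaves on $\Gm$ over $k$ attached to the standard additive character $\psi$ and the six characters
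$$\chi^{20},\quad\chi^{25},\quad\chi^6,\quad\chi^{12},\quad\chi^{18},\quad\chi^{24}.$$
We use the following facts from \cite[Ch.~4, 7]{Ka88}. These sheaves have rank $6$ and weight $5$. They are tame at $0$, with the six listed characters as local monodromy. They are totally wild at $\infty$, with Swan conductor $1$. Their geometric determinant is the product of the six characters, which here is the quadratic character.

The trace at $t$ is $-\sum\psi(x_1+\dots+x_6)\prod\chi_i(x_i)$, summed over $x_1\cdots x_6=t$, where the $\chi_i$ are the six characters. It lies in $E$. Indeed, $\Gal(\Qb/E)$ permutes the $\chi_i$, and replaces $\psi(x)$ by $\psi(ax)$ with $a\in\FF_7^\times$; and such an $a$ is a square in $k$ with $a^6=1$.

\subsubsection{Local monodromy}\label{sss:mon}
A suitable generator $\tau_0$ of tame inertia at $0$ has characteristic polynomial
$$(T-\omega^2)(T+\omega)\,\Phi_5(T),$$
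where $\Phi_5$ is the fifth cyclotomic polynomial.

At $\infty$, the inertia representation is induced, along $x\mapsto x^6$, from the product of a nontrivial Artin--Schreier character $\psi(ax)$ and a tame character $\eta$ \cite[1.14]{Ka88}. Its determinant is $\eta$ times the quadratic character, so $\eta=1$. Thus inertia acts through $\Sigma=\FF_7\rtimes\FF_7^\times$, by the permutation representation on the vectors of sum zero in $7$ coordinates. This is absolutely irreducible, even modulo any $\lambda\nmid7$.

Since $\tau_0$ has a simple eigenvalue in $E$, the sheaves are defined over $E_\lambda$. They form an $E$-compatible system $\{V_\lambda\}$. Put $V_\ell=\bigoplus_{\lambda|\ell}V_\lambda$. By purity and irreducibility, $V_\ell$ carries a Hermitian form $h_\ell$ over $E\otimes\Q_\ell$, unique up to a scalar, on which the fundamental group acts with multiplier $7^{5\deg}$.

\subsubsection{A discriminant}\label{sss:disc}
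Let $U_\ell=\ker\Phi_5(\tau_0)\subset V_\ell$. It has rank $4$, so its discriminant modulo norms does not change when $h_\ell$ is scaled. We claim that {\sl $-\operatorname{disc}U_\ell$ is a norm from $E\otimes\Q_\ell$ for every $\ell$}.

We may assume that $\ell$ does not split in $E$. Take a stable lattice in $V_\ell$. By residual irreducibility its dual is homothetic to it. The three factors of the characteristic polynomial of $\tau_0$ have pairwise resultants which are units of $\Z[\omega]$. So the lattice is an orthogonal sum of two lines and a lattice in $U_\ell$. Scale $h_\ell$ so that one line is unimodular. Then the whole lattice is unimodular, and so is its part in $U_\ell$.

For inert $\ell$, all units are norms and we are done. For $\ell=3$, reduction modulo $\sqrt{-3}$ gives a nondegenerate quadratic space of dimension $4$ over $\FF_3$ with an isometry of order $5$. The orthogonal group of the split space has order $1152$, so our space is not split. Hence the discriminant is $-1$ modulo $3$. Units congruent to $1$ modulo $3$ are norms, which proves the claim.

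It follows that a Hermitian space over $E$ which is similar to $U_\ell$ for all $\ell\ne7$ is indefinite. Indeed, minus its discriminant is a norm at every finite place, including the split prime $7$, and so is positive by Hilbert reciprocity.

\subsubsection{Global monodromy}
Let $G$ be the geometric monodromy group. It is infinite. Otherwise, (\ref{thm:universal}) and (\ref{lem:formal}) would show that the geometric representations come from one representation of a finite group, realized in a central simple $E$-algebra. This algebra is split, because $\tau_0$ has a simple eigenvalue in $E$. The representation then carries a definite invariant Hermitian form, contrary to (\ref{sss:disc}).

The semisimple group $G^0$ has at most $6$ isotypic components. They are permuted through a quotient of order prime to $7$, hence through a Kummer cover. The eigenvalues of $\tau_0$ are not stable under multiplication by any root of unity other than $1$, so there is only one component. The element $\tau_0^{15}$ is a reflection, and so cannot preserve a tensor decomposition with factors of dimensions $2$ and $3$. Hence $G^0$ is irreducible.

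An irreducible connected semisimple group normalized by a reflection is special linear, orthogonal or symplectic \cite[Ch.~1]{Ka90}. The last two cases would make the eigenvalues of $\tau_0$ stable under a map $z\mapsto c/z$, and they are not. So $G^0=\SL_6$. Since the weight is nonzero, the arithmetic monodromy group is $\GL_6$ on every finite cover.

\subsubsection{Two closed points}
By \cite[Th.~9.8]{De73}, the traces of the local Weil groups at $0$ and $\infty$ lie in $E$ and are independent of $\lambda$. All automorphisms of $\Sigma$ are inner, so some Frobenius lift at $\infty$ acts as a scalar $c\in E$. Multiply it by an inertia element which maps to a generator $\tau_\infty$ of $\FF_7^\times\subset\Sigma$. We obtain an element $F_\infty$ whose eigenvalues are the six numbers $c\zeta$ with $\zeta^6=1$.

At $0$, let $F_0=\varphi^N\tau_0$, where $\varphi$ is a Frobenius lift. The element $\varphi$ preserves the eigenlines of $\tau_0$. Choose $N>0$ so as to kill every ratio of eigenvalues of $\varphi$ which is a root of unity. Then $F_0$ has distinct eigenvalues, and $U_\ell=\ker Q(F_0)$ for a polynomial $Q\in E[T]$ independent of $\ell$.

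For $z=0,\infty$, the element $F_z$ and the kernel of the inertia action generate an open subgroup of the decomposition group. Over the corresponding local field the system is unramified, with Frobenius $F_z$. By weak approximation and Krasner's lemma, some connected finite cover of $\PP^1$ has these two local fields as its completions at points $x_0$ and $x_\infty$. Let $X$ be the union of $x_0$, $x_\infty$ and the inverse image of $\Gm$. We obtain an $E$-compatible system on $X$ with $G_\lambda=\GL_6$, for which $x_0$ and $x_\infty$ are semisimple.

\subsubsection{Conclusion}
Suppose that $\Delta$ contains Frobenius elements at both points. The algebra of (\ref{lem:formal}) is central simple over $E$. It is split, because the Frobenius at $x_\infty$ has a simple eigenvalue in $E$. So $\Delta$ acts on an $E$-space $V$ with $V\otimes\Q_\ell\cong V_\ell$. This action preserves, with multiplier $7^{5\deg}$, a Hermitian form $h$ which is proportional to $h_\ell$ for every $\ell$.

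The form $h_\ell$ is $\Sigma$-invariant, so it is proportional to the standard form on the vectors of sum zero in $(E\otimes\Q_\ell)^7$. Let $a_1,\dots,a_6\in\Q_{>0}$ be the values of the standard form on eigenvectors of $\tau_\infty$ in $E^7$ of sum zero. Let $b_1,\dots,b_6\in\Q^\times$ be the values of $h$ on the corresponding eigenvectors of the Frobenius at $x_\infty$. Each $b_ia_j/(b_ja_i)$ is a local norm at every $\ell\ne7$, and also at the split prime $7$. It is therefore positive. So $h$ is definite.

On the other hand, the Frobenius at $x_0$ and the polynomial $Q$ cut out a subspace of $V$ which is similar to $U_\ell$ for every $\ell$. By (\ref{sss:disc}) this subspace is indefinite, a contradiction. \qed

\end{document}
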